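\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{para}[equation]{}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prp}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\KX}{\mathrm{KX}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\diam}{diam}

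\title{Rays of expanders and the coarse Novikov conjecture for groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The coarse Novikov conjecture asserts that the coarse assembly map of a metric space with bounded geometry is injective.
We prove that it fails, even rationally, for the fundamental group of a finite aspherical $2$-complex.
The class in the kernel is carried by a subgroup $\bZ^2$. We detect it in the maximal Roe algebra by lifting operators to a covering with large systole at infinity.
We also construct a finitely generated group of geometric dimension two whose Roe algebra has no K-theory at all, although its coarse K-homology is rationally non-trivial.
\end{abstract}

\section{Introduction}\label{section:1}
For a proper metric space $X$, the coarse index defines the assembly map
\[ \mu \colon \KX_*(X) \to \K_*(C^*(X)) \]
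from the coarse K-homology of $X$ to the K-theory of its Roe algebra \cite{Roe93,HR95}.
The coarse Novikov conjecture states that $\mu$ is injective when $X$ has bounded geometry.
Its central case is that of a finitely generated group with a word metric, or equivalently the universal covering of a closed manifold when the group is finitely presented.
The conjecture holds for spaces of finite asymptotic dimension \cite{Yu98}, and more generally for spaces which coarsely embed into a Hilbert space \cite{Yu00} or a uniformly convex Banach space \cite{KY06}.

On the negative side, the early counterexamples \cite{Yu98,DFW03} do not have bounded geometry.
Higson--Lafforgue--Skandalis \cite{HLS02} showed that $\mu$ need not be bijective for expanders, but for expanders of large girth it is surjectivity which fails, while injectivity holds \cite{WY12}.
Recently, OpenAI \cite{OAI26a} disproved the conjecture for a coarse disjoint union of finite graphs of bounded degree.
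Another preprint \cite{OAI26b} constructs a finitely generated torsion-free group whose reduced Baum--Connes assembly map is not rationally injective.
Neither statement decides the coarse Novikov conjecture for groups.
A class carried by a subspace may die in the coarse K-homology of an ambient group, and an equivariant class may die when the group action is forgotten.
The purpose of this paper is to disprove the conjecture for groups. We use no result of these two preprints.

We call a presentation \emph{aspherical} if its presentation $2$-complex is aspherical. All presentations in this introduction have finitely many generators.
Recall that $\mu$ factors through the maximal assembly map $\mu_{\max}\colon \KX_*(X) \to \K_*(C^*_{\max}(X))$ of Gong--Wang--Yu \cite{GWY08}.

\begin{defn}
Let $\Lambda \cong \bZ^2$ be a subgroup of a finitely generated group $\Gamma$.
We write $[\Lambda] \in \KX_0(\Gamma)$ for the image of the fundamental class $[\bR^2] \in \K_0(\bR^2) \cong \KX_0(\Lambda)$ under the inclusion.
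\end{defn}

The first main theorem is the following.

\begin{thm}\label{thm:main}
There are a group $H$ with a finite aspherical presentation and a subgroup $\Lambda \cong \bZ^2$ of $H$ such that $\mu_{\max}([\Lambda]) \in \K_0(C^*_{\max}(H))$ has infinite order, while $\mu([\Lambda])=0$ in $\K_0(C^*(H))$.
In particular, the coarse assembly map of $H$ is not rationally injective.
\end{thm}

The conjecture is invariant under coarse equivalence, and every finitely presented group is the fundamental group of a closed $n$-manifold for each $n\geq 4$. Hence we get the following.

\begin{cor}
The coarse Novikov conjecture fails for the universal covering of a finite aspherical $2$-complex, and for the universal covering of a closed manifold in each dimension $n \geq 4$.
\end{cor}

The manifolds in this corollary are not claimed to be aspherical. We do not decide the conjecture for closed aspherical manifolds.

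The proof has two ingredients.
The first is the method by which Kubota \cite{Kub21a} showed that infinite $\mathcal{KO}$-width forces the Rosenberg index to be non-zero (see also \cite{KS21,Kub21b}).
If short loops far from a boundary lift to loops in a covering, then operators of finite propagation lift multiplicatively modulo the boundary, and the lift extends to the maximal Roe algebra.
We apply this to a contractible $2$-complex from which one $2$-cell has been removed.
It shows that $[\Lambda]$ survives in \emph{every} group with an aspherical presentation which contains $\Lambda$ (Proposition \ref{prp:max}).
This robustness allows us to use Sapir's embedding theorem \cite{Sap14} without knowing anything about the geometry of the embedding.
The proposition is a coarse counterpart of the theorem of Hanke--Schick \cite{HS08} on classes of degree two, and its index computation is the flux insertion argument from the quantum Hall effect \cite{ASS94}.

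The second ingredient is an Eilenberg swindle.
If $\Lambda \times \bN$ is coarsely embedded in a group, then the usual swindle \cite{HRY93} kills $[\Lambda]$ both in coarse K-homology and in the Roe algebra.
We replace the points of $\bN$ by larger and larger expanders, and use the ghost projection of \cite{HLS02} onto their constant functions.
To compose such projections, it suffices to join neighboring expanders by a positive proportion of edges, and these edges may be chosen to create no short cycles.
The resulting graph behaves as a half-space for the reduced Roe algebra, but it fits into a group of dimension two.
We produce the group by graphical small cancellation \cite{Gro03,Gru15,Osa20}.

We then go further and apply this swindle to a copy of a group inside the group itself, in the spirit of the construction of acyclic groups in \cite{BDH80}.
The second main theorem says that the Roe algebra of a group can lose all the information in its coarse K-homology.

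\begin{thm}\label{thm:main2}
There is a finitely generated group $Q$ with an aspherical presentation such that $\K_*(C^*(Q))=0$, while the image of $\mu_{\max} \colon \KX_0(Q) \to \K_0(C^*_{\max}(Q))$ contains an element of infinite order.
\end{thm}

\begin{cor}
The coarse assembly map of $Q$ is identically zero, although $\KX_0(Q)\otimes \mathbb{Q} \neq 0$.
Every Dirac operator on a regular $Q$-covering of a closed manifold has vanishing coarse index.
\end{cor}

\section{Proof of Theorem \ref{thm:main}}\label{section:main}
Let $\cH=\ell^2(\bN)$ and $\bK=\bK(\cH)$.
For a countable group $\Gamma$, we regard an operator $T$ on $\ell^2(\Gamma)\otimes \cH$ as a matrix with entries $T(x,y)$.
For a subgroup $L \subset \Gamma$, we say that $T$ is \emph{$L$-controlled} if there is a finite subset $F\subset L$ such that $T(x,y)=0$ unless $y^{-1}x \in F$.
Let $\bC[\Gamma;L]$ be the $\ast$-algebra of bounded $L$-controlled operators with compact entries, and let $C^*(\Gamma;L)$ be its norm closure.
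Its elements are approximated by finite sums of operators $b\rho_h$, where $b \in \ell^\infty(\Gamma,\bK)$, $h \in L$ and $\rho_h\delta_x=\delta_{xh}$. Thus
\begin{equation}\label{eq:crossed}
C^*(\Gamma;L)\cong \ell^\infty(\Gamma,\bK)\rtimes_r L .
\end{equation}
The Roe algebra is $C^*(\Gamma)=C^*(\Gamma;\Gamma)$, and $C^*_{\max}(\Gamma)$ is the enveloping C*-algebra of $\bC[\Gamma;\Gamma]$.

\subsection{Systole of a punctured $2$-complex}
In this subsection and the next, $\Gamma$ is a finitely generated group with an aspherical presentation, possibly with infinitely many relators, and $\Lambda=\langle \lambda_1,\lambda_2\rangle \cong \bZ^2$ is a subgroup.

\begin{lem}\label{lem:systole}
There is a function $\alpha \colon \Gamma\times\Gamma \to \bZ$ with $\alpha(y,x)=-\alpha(x,y)$ which has the following properties.
\begin{enumerate}
\item For any $h,h' \in \Gamma$, we have $\alpha(x,xh)+\alpha(xh,xhh')=\alpha(x,xhh')$ for all but finitely many $x \in \Gamma$.
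\item The total flux through $\Lambda$,
\[ d:=\sum_{x \in \Lambda}\big( \alpha(x,x\lambda_1)+\alpha(x\lambda_1,x\lambda_1\lambda_2)+\alpha(x\lambda_1\lambda_2,x\lambda_2)+\alpha(x\lambda_2,x)\big), \]
is non-zero. (The sum is finite by (1).)
\end{enumerate}
\end{lem}
\begin{proof}
Let $X$ be the universal covering of the presentation complex.
Since $\Gamma$ is torsion-free, we can choose a word $w_h$ representing each $h\in\Gamma$ in such a way that $w_1$ is empty and $w_{h^{-1}}=w_h^{-1}$.
Let $c \in C_2(X)$ be the chain bounded by the loop $w_{\lambda_1}w_{\lambda_2}w_{\lambda_1}^{-1}w_{\lambda_2}^{-1}$ based at $1$.
It is the image of the unit square under an augmentation preserving map $C_*(\bR^2)\to C_*(X)$ of free $\bZ\Lambda$-resolutions of $\bZ$.
Hence its image in $\bZ\otimes_{\Lambda}C_2(X)$ represents a generator of $H_2(\Lambda;\bZ)\cong\bZ$, and in particular is non-zero.
This means that there is a $2$-cell $\sigma$ of $X$ whose indicator cochain $1_\sigma$ satisfies $\sum_{x \in \Lambda}1_\sigma(xc)\neq 0$.

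As $X$ is a contractible $2$-complex, $1_\sigma$ is the coboundary of an integral $1$-cochain.
Define $\alpha(x,xh)$ to be the value of this $1$-cochain on the path which starts at $x$ and has label $w_h$.
Then $d=\sum_{x \in \Lambda}1_\sigma(xc)$, which proves (2).
The loop $w_hw_{h'}w_{hh'}^{-1}$ based at $1$ bounds a finite chain $c'$, and the difference of the two sides in (1) is $1_\sigma(xc')$.
It vanishes for all but finitely many $x$ because $\Gamma$ acts freely on the cells.
\end{proof}

The $1$-cochain in this proof defines a $\bZ$-covering of the Cayley graph.
Property (1) says that, for each $r>0$, all loops of length at most $r$ outside some finite set lift to loops.
That is, the relative systole of the covering tends to infinity at infinity. This replaces the systole estimate for wide bands in \cite{Kub21a}.

\subsection{Lifting finite propagation operators}
We describe operators on the $\bZ$-covering by their Fourier transforms.
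Let $J:=C(\bT)\otimes \bK(\ell^2(\Gamma)\otimes\cH)$. Its multiplier algebra $\cM(J)$ consists of the bounded $\ast$-strongly continuous operator valued functions on $\bT$.

\begin{para}\label{para:lift}
For $T\in\bC[\Gamma;\Gamma]$, define the lift $\widetilde{T}$ by
\[ \widetilde{T}_z(x,y):=z^{\alpha(x,y)}\,T(x,y) \qquad (z \in \bT). \]
Writing $T$ as a finite sum of operators $b\rho_h$, we see that $\widetilde{T}\in\cM(J)$. The lift is linear and $\ast$-preserving.
By Lemma \ref{lem:systole} (1), the matrix $\widetilde{S}\widetilde{T}-\widetilde{ST}$ has only finitely many non-zero entries, and each of them is a Laurent polynomial with coefficients in $\bK$. So it belongs to $J$.
By maximality of the norm, we obtain a $\ast$-homomorphism
\[ s\colon C^*_{\max}(\Gamma)\to\cM(J)/J . \]
Composing with the boundary map in K-theory, we set
\[ \theta:=\partial\circ s_*\colon \K_0(C^*_{\max}(\Gamma))\to\K_1(J)\cong\bZ . \]
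\end{para}

\begin{prp}\label{prp:max}
We have $\theta(\mu_{\max}([\Lambda]))=\pm d$. In particular, $\mu_{\max}([\Lambda])$ has infinite order.
\end{prp}
\begin{proof}
By naturality of $\mu_{\max}$, it suffices to evaluate on $\mu([\bR^2])$ the map $\theta$ defined on $C^*_{\max}(\Lambda)=C^*(\Lambda)$ by the restriction of $\alpha$ to $\Lambda\times\Lambda$.

Identify $\Lambda$ with $\bZ^2\subset\bC$, and fix a point $x_0\in\bC$ lying on no line through two lattice points.
Put $u(x):=(x-x_0)/|x-x_0|=e^{2\pi i\vartheta(x)}$ with $0\leq\vartheta(x)<1$.
Let $2\pi\omega(x,y)\in(-\pi,\pi)$ be the signed angle at $x_0$ from $x$ to $y$, and put
\[ \alpha_0(x,y):=\omega(x,y)+\vartheta(x)-\vartheta(y)\in\{-1,0,1\}. \]
The function $\alpha_0$ has property (1) of Lemma \ref{lem:systole} and has total flux $1$.
Therefore the restriction of $\alpha-d\cdot\alpha_0$ to the edges of the square grid has a finitely supported coboundary of total sum zero.
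Since $H^2_c(\bR^2;\bZ)\cong\bZ$ and $H^1(\bR^2;\bZ)=0$, this restriction is the sum of a finitely supported cochain and the coboundary of a function $\kappa\colon\Lambda\to\bZ$.
By property (1), for each $h\in\Lambda$ we get
\[ \alpha(x,xh)=d\cdot\alpha_0(x,xh)+\kappa(xh)-\kappa(x) \]
for all but finitely many $x$.
Conjugation by the unitary multiplier $z^{\kappa}$ does not change $\theta$. Hence we may assume that $\alpha=d\cdot\alpha_0$.

Now $\widetilde{T}_z$ is norm continuous in $z$.
For $0\leq\tau\leq1$, let $U_\tau$ be multiplication by $e^{2\pi i\tau d\vartheta}$.
For fixed $h$ we have $\omega(x,xh)\to0$ as $x\to\infty$. It follows that
\[ \widetilde{T}_{\exp(2\pi i\tau)}\equiv U_\tau TU_\tau^* \]
modulo compact operators.
Thus $s$ sends a projection $P$ over the unitization of $C^*(\Lambda)$ to the loop of projections $U_\tau PU_\tau^*$ in the Calkin algebra, with $U_0=1$ and $U_1=u^d$.
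Up to a universal sign, the image of such a loop under $\partial$ is the Fredholm index of its monodromy. Hence
\[ \theta([P])=\pm\Ind(Pu^dP)=\pm d\cdot\Ind(PuP). \]
The map $[P]\mapsto\Ind(PuP)$ is Roe's pairing with the generator $[u]$ of $\K^1$ of the circle at infinity \cite[Chapter 5]{Roe93}.
Its value on $\mu([\bR^2])$ is the pairing of $[\bR^2]$ with the Bott class, which is $\pm1$.
\end{proof}

\subsection{A ray of expanders in a group}
We first recall the results on small cancellation which we use.
A \emph{labelling} of a graph assigns an orientation and a letter to each edge. It is \emph{reduced} if a path is determined by its initial vertex and its label.
A \emph{piece} is a path without backtracking whose label is also the label of another path.
A reduced labelling satisfies $C'(1/6)$ if every piece contained in a simple closed path $\gamma$ has length less than $|\gamma|/6$.

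\begin{thm}[{\cite[Theorem 2.7 and Remark 2.8]{Osa20}}]\label{thm:Osajda}
Let $0<\lambda\leq1/6$. Let $(\Theta_n)$ be finite connected graphs of bounded degree such that $\diam\Theta_n/\girth\Theta_n$ is bounded and $1<\lfloor\lambda\girth\Theta_n\rfloor<\lfloor\lambda\girth\Theta_{n+1}\rfloor$.
Then $\bigsqcup_n\Theta_n$ has a reduced labelling by a finite alphabet such that every piece in $\Theta_n$ has length less than $\lambda\girth\Theta_n$.
If the sequence is recursive, the labelling can be chosen to be recursive.
\end{thm}

\begin{thm}[{\cite[Theorem 2.18 and Lemma 4.1]{Gru15}}]\label{thm:Gruber}
Let $\Sigma$ be a connected graph with a $C'(1/6)$ labelling. Consider the presentation whose generators are the letters and whose relators are the labels of the basis of $\pi_1(\Sigma)$ given by a spanning tree.
This presentation is aspherical, and the label preserving maps from $\Sigma$ to the Cayley graph of the presented group are injective.
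\end{thm}

In \cite{Gru15} the alphabet is finite. Both conclusions extend to countable graphs over infinite alphabets, by exhausting $\Sigma$ with finite subgraphs which meet the spanning tree in a spanning tree.

Fix $m\geq1$. We now construct a graph $\cY$ depending only on $m$.

\begin{para}\label{para:graph}
For large $k$, let $q_k$ be the least prime in $[2^k,2^{k+1})$ which is congruent to $1$ modulo $4$, and let $Y_k$ be the $6$-regular Ramanujan graph $X^{5,q_k}$ of \cite{LPS88}.
These graphs are connected, their Laplacians have a uniform spectral gap, and
\[ 8^k/4\leq|Y_k|\leq8^{k+1},\qquad \girth Y_k\geq k/2,\qquad \diam Y_k=O(k). \]
Put $D:=2m+9$ and fix a rational number $0<\varepsilon\leq1/2$ with $D^\varepsilon\leq2$.
Let $k_0=2^{j_0}$ be large, as specified below. We call $k$ the \emph{level} of the vertices of $Y_k$.

Starting from $\bigsqcup_{k\geq k_0}Y_k$, we add sets $E_{k,i}$ of oriented edges, for $k\geq k_0$ and $0\leq i\leq m$.
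The edges of $E_{k,0}$ go from $Y_k$ to $Y_{k+1}$, and those of $E_{k,i}$ with $i\geq1$ go from $Y_k$ to $Y_k$.
Each $E_{k,i}$ consists of $8^k/16$ edges, with distinct initial vertices and distinct terminal vertices.
We add the edges one at a time, and require that the endpoints of a new edge of $E_{k,i}$ are at distance at least $\varepsilon k$ in the graph built so far.
This is possible if $k_0$ is large. Indeed, a ball of radius $\varepsilon k$ has at most $D^{\varepsilon k+1}\leq D2^k$ vertices, while at least $3\cdot 8^k/16$ vertices are available for each endpoint.

Finally, we add a root $o$ and one edge from $o$ to a vertex of $Y_{k_0}$. We put $Y_{k_0-1}:=\{o\}$, and let $E_{k_0-1,0}$ consist of this edge.
Orient the edges of the $Y_k$ in any recursive way.
The result is a connected recursive graph $\cY$ of degree at most $D$. Let $V$ be its vertex set.
\end{para}

We note that every non-trivial closed path $\gamma$ in $\cY$ without backtracking which visits level $k$ satisfies
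\begin{equation}\label{eq:girth}
|\gamma|\geq\varepsilon k/2 .
\end{equation}
Indeed, $\gamma$ contains a simple cycle. Either this cycle lies in some $Y_j$, or the last of its edges to be added belongs to some $E_{j,i}$.
In both cases $|\gamma|\geq\varepsilon j$ and $|k-j|\leq|\gamma|$, which gives \eqref{eq:girth}.

\begin{lem}\label{lem:label}
If $k_0$ is large enough, then $\cY$ has a recursive reduced labelling $\ell$ by a finite alphabet $S$ such that the letter of the edge at $o$ is used only once, and every piece visiting level $k$ has length less than $\varepsilon k/12$.
\end{lem}
\begin{proof}
For $j\geq j_0$, let $W_j$ be the subgraph induced on the levels $k\geq k_0$ with $2^{j-1}\leq k<2^{j+2}$.
We claim that $2\diam W_j+1\leq C2^j$ for an integer $C$ independent of $j$ and $k_0$.
Put $\eta:=2^{-11}$.
A subset of $Y_k$ of density at least $1-\eta$ contains at least half of the initial vertices of $E_{k,0}$. So its neighbors have density at least $\eta$ in $Y_{k+1}$.
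By expansion, a bounded number of further steps in $Y_{k+1}$ raises the density to at least $1-\eta$.
Hence the ball of radius $\diam Y_k+O(k'-k)$ around a vertex of $Y_k$ meets $Y_{k'}$ for $k'\geq k$, and the claim follows.
Together with \eqref{eq:girth}, it gives
\[ \varepsilon2^{j-2}\leq\girth W_j\leq C2^j . \]

Put $\lambda:=\varepsilon/(12C)$. Choose $r\geq3$ with $\varepsilon2^{r-2}\geq2C$, and take $j_0$ so large that $\lambda\varepsilon2^{j_0-2}\geq2$.
For each residue class modulo $r$, the graphs $W_j$ with $j$ in this class are pairwise disjoint and satisfy the assumptions of Theorem \ref{thm:Osajda}. Label them by that theorem.
For an oriented edge $e$ of $\cY$ not at $o$, let $\ell(e)$ be the $r$-tuple which records, for each class, the letter or inverse letter read along $e$, or a blank if $e$ lies in no graph of the class.
Give the edge at $o$ a new letter.
Apart from that edge, all edges at a vertex of level $k\in[2^j,2^{j+1})$ lie in $W_j$. Hence $\ell$ is reduced.

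Let $\pi\neq\pi'$ be paths without backtracking with the same label. They avoid $o$.
Suppose that $\pi$ visits a vertex of level $k\in[2^j,2^{j+1})$ and has length at least $n:=\lceil\lambda\girth W_j\rceil$.
Since $n\leq2^{j-1}$, a subpath of $\pi$ of length $n$ through this vertex lies in $W_j$.
The corresponding subpath of $\pi'$ has no blank in the class of $j$, and so it lies in a single graph of this class.
By Theorem \ref{thm:Osajda} the two subpaths coincide. As $\ell$ is reduced, we get $\pi=\pi'$, a contradiction.
Therefore $|\pi|<\lambda\girth W_j\leq\lambda Ck=\varepsilon k/12$.
\end{proof}

\begin{para}\label{para:group}
Let $\Lambda=\langle a_1,\dots,a_m\mid P\rangle$ be any group with $m$ generators.
For an oriented edge $e$ of $\cY$, put $v(e):=a_i$ if $e\in E_{k,i}$ for some $k$ and some $i\geq1$, and $v(e):=1$ otherwise. Put $w(e):=\ell(e)v(e)$.
We extend $v$ and $w$ multiplicatively to paths, with $v(e^{-1})=v(e)^{-1}$ and $w(e^{-1})=w(e)^{-1}$.
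Fix a breadth-first spanning tree of $\cY$ rooted at $o$. For an edge $e$ outside it, let $c_e$ be the associated loop at $o$, and put $r_e:=w(c_e)v(c_e)^{-1}$.
Define
\[ G(P):=\big\langle a_1,\dots,a_m,\,S \ \big|\ P,\ (r_e)_e\big\rangle . \]
The words $r_e$ do not depend on $P$.
Killing $S$ defines a retraction $G(P)\to\Lambda$, so $\Lambda$ is a subgroup of $G(P)$.

Since $w(c)=v(c)$ in $G(P)$ for every loop $c$ at $o$, there is a well-defined map
\[ f\colon V\to G(P),\qquad f(y):=v(\pi)^{-1}w(\pi), \]
where $\pi$ is any path from $o$ to $y$. It satisfies $f(o)=1$ and, for every edge $e$ from $y$ to $y'$,
\begin{equation}\label{eq:edge}
v(e)f(y')=f(y)w(e).
\end{equation}
\end{para}

\begin{lem}\label{lem:group}
The map $f$ is injective. If the presentation of $\Lambda$ is aspherical, then so is the above presentation of $G(P)$. The set of cyclic reductions of the words $r_e$ is recursive.
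\end{lem}
\begin{proof}
Consider the covering of $\cY$ with vertex set $\Lambda\times V$ which has an edge $(g,e)$ from $(g,y)$ to $(gv(e),y')$ for each edge $e$ from $y$ to $y'$.
Label this edge by $(g,\ell(e))\in\Lambda\times S$.
Let $\Sigma$ be the graph obtained by identifying all the vertices $(g,o)$ to one vertex $\ast$. Its labelling is reduced.

We check $C'(1/6)$. Let $\pi$ be a piece of positive length in a simple closed path $\gamma$ of $\Sigma$, and let $\pi'\neq\pi$ have the same label.
The labels of the edges at $\ast$ are used only once, so $\pi$ and $\pi'$ avoid $\ast$.
Their projections to $\cY$ have the same label. They are distinct, because an edge of $\Sigma$ is determined by its projection and its label.
Thus $\pi$ projects to a piece of $\cY$.
After deleting its two edges at $\ast$, if there are any, $\gamma$ projects to a non-trivial closed path without backtracking which contains this piece.
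By Lemma \ref{lem:label} and \eqref{eq:girth}, we get $|\pi|<|\gamma|/6$.

Let $N$ be the kernel of $G(P)\to\Lambda$, and let $Z$ be the covering of the presentation complex of $G(P)$ corresponding to $N$.
The complex $Z$ consists of the universal covering $Z_0$ of the presentation complex of $\Lambda$, a loop $(g,s)$ at each vertex $g$ for each $s\in S$, and the lifts of the cells $r_e$.
The preimage of the spanning tree of $\cY$ is a spanning tree of $\Sigma$.
In $Z/Z_0$, the lifts of the cells $r_e$ are attached along the labels of the associated basis of $\pi_1(\Sigma)$.
So $Z/Z_0$ is the presentation complex of Theorem \ref{thm:Gruber}.
As $Z_0$ is simply connected, its fundamental group is $N$.
The element $f(y)\in N$ is the label of a path in $\Sigma$ from $\ast$ to $(1,y)$, and hence $f$ is injective.
If $Z_0$ is contractible, then $Z\simeq Z/Z_0$ is aspherical.

Finally, the words $r_e$ can be listed effectively, level by level.
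Killing the $a_i$ sends $r_e$ to $\ell(c_e)$. By \eqref{eq:girth}, the cyclically reduced length of $r_e$ is therefore at least $\varepsilon k/2$ if $e$ has an endpoint of level $k$.
This proves the last assertion.
\end{proof}

\subsection{K-theory of the reduced Roe algebra}
We keep the notation of \ref{para:group} and write $G=G(P)$.

\begin{prp}\label{prp:swindle}
For every countable group $\Gamma$ containing $G$, the inclusion $C^*(\Gamma;\Lambda)\to C^*(\Gamma;G)$ induces the zero map in K-theory.
\end{prp}
\begin{proof}
We work on the Hilbert space $(\ell^2(\Gamma)\otimes\cH)\otimes\ell^2(V)$, and place the summand indexed by $(g,y)\in\Gamma\times V$ at the point $gf(y)\in\Gamma$.
Let $\chi_x$ be the projection onto the summands placed at $x$.
With the entries $\chi_xA\chi_{x'}$, the notion of a $G$-controlled operator $A$ makes sense on this space.
Let $\cA$ be the closure of the algebra of $G$-controlled operators, and let $\cC\subset\cA$ be the ideal obtained as the closure of those with compact entries.
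The ranges of the $\chi_x$ are separable and infinite dimensional, so $\cC\cong C^*(\Gamma;G)$.
Moreover, the corner embedding
\[ \iota\colon C^*(\Gamma;G)\to\cC,\qquad \iota(T)=T\otimes p_o, \]
where $p_o$ is the projection onto $\bC\delta_o$, is an isomorphism in K-theory. Indeed, under a suitable identification it is conjugation by a diagonal isometry.

Let $\xi_k\in\ell^2(V)$ be the normalized indicator function of $Y_k$, for $k\geq k_0-1$.
Let $p$ be the projection onto the closed span of the $\xi_k$. Let $t$ be the partial isometry with $t^*t=p$ and $t\xi_k=\xi_{k+1}$, so that $tt^*=p-p_o$.

\emph{Step 1: the operators $1\otimes t$ and $T\otimes p$, for $T\in C^*(\Gamma;\Lambda)$, belong to $\cA$.}
By \eqref{eq:edge}, passing from $(g,y)$ to $(gv(e),y')$ along an edge $e$ multiplies the position on the right by $w(e)$, and $w(e)$ takes finitely many values.
Let $\Delta$ be the direct sum of the Laplacians of the graphs $Y_k$. Since $v=1$ on their edges, $1\otimes\Delta$ is $G$-controlled.
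By the uniform spectral gap, $1\otimes p\in\cA$.

For $0\leq i\leq m$, let $U_i$ be the partial isometry on $\ell^2(V)$ which sends $\delta_y$ to $\delta_{y'}$ for each edge of $\bigcup_kE_{k,i}$ from $y$ to $y'$. For $i\geq1$, we also let $U_i$ fix $\delta_o$.
Then $1\otimes U_0$ and $\rho_{a_i}\otimes U_i$ are $G$-controlled.
For $k\geq k_0$ and $i\geq1$ we have
\[ \langle U_0\xi_k,\xi_{k+1}\rangle=\frac{|E_{k,0}|}{\sqrt{|Y_k||Y_{k+1}|}}\geq2^{-10},\qquad
\langle U_i\xi_k,\xi_k\rangle=\frac{|E_{k,i}|}{|Y_k|}\geq2^{-7}, \]
and the corresponding numbers for $k=k_0-1$ are positive.
Hence there are bounded functions $d_i$ on $V$, depending only on the level, such that $pU_0p\,d_0=t$ and $pU_ip\,d_i=p$ for $i\geq1$.
It follows that $1\otimes t$ and $\rho_{a_i}\otimes p$ belong to $\cA$.
For $b\in\ell^\infty(\Gamma,\bK)$, the operator $b\otimes1$ commutes with every $\chi_x$.
So $b\rho_h\otimes p\in\cA$ for all $h\in\Lambda$, which proves Step 1.

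\emph{Step 2: we have $T\otimes p\in\cC$ for $T\in C^*(\Gamma;\Lambda)$.}
It suffices to treat $A=b\otimes p$ with $b\in\ell^\infty(\Gamma,\bK)$.
Let $p_k$ be the projection onto $\bC\xi_k$.
For fixed $x$, the operator $\chi_xA$ is the orthogonal sum of the compact operators $\chi_x(b\otimes p_k)$.
By injectivity of $f$, for each $g\in\Gamma$ there is at most one $y\in Y_k$ with $gf(y)=x$. Therefore
\[ \|\chi_x(b\otimes p_k)\|\leq\|b\|\,|Y_k|^{-1/2}\to0, \]
and $\chi_xA$ is compact.

We deduce that $A\in\cC$ by a standard argument (cf.\ \cite{MV23}).
Given $\delta>0$, enumerate $\Gamma=\{x_1,x_2,\dots\}$ and choose finite rank projections $e_n\leq\chi_{x_n}$ with $\|(\chi_{x_n}-e_n)A\|\leq2^{-n}\delta$.
The strong sum $e=\sum_ne_n$ belongs to $\cC$. Hence $eA\in\cC$, and $\|A-eA\|\leq\delta$. This proves Step 2.

\emph{Step 3: the swindle.}
By Step 2, $\Psi(T):=T\otimes p$ is a $\ast$-homomorphism $C^*(\Gamma;\Lambda)\to\cC$. It is the orthogonal sum
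\[ \Psi(T)=\iota(T)+(1\otimes t)\Psi(T)(1\otimes t)^*. \]
By Step 1, $1\otimes t$ is a multiplier of $\cC$, and its source projection acts as the identity on the image of $\Psi$.
So the second summand induces the same map as $\Psi$ in K-theory.
Hence the restriction of $\iota$ to $C^*(\Gamma;\Lambda)$ induces the zero map. Since $\iota_*$ is an isomorphism, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\Lambda=\langle a_1,a_2\mid[a_1,a_2]\rangle$.
By Lemma \ref{lem:group}, the corresponding group $G$ has an aspherical recursive presentation with finitely many generators.
Sapir's theorem \cite[Theorem 1.1]{Sap14} states that every such group embeds into a group $H$ with a finite aspherical presentation.
By Proposition \ref{prp:max}, the class $\mu_{\max}([\Lambda])\in\K_0(C^*_{\max}(H))$ has infinite order. Hence so does $[\Lambda]\in\KX_0(H)$.
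On the other hand, $\mu([\Lambda])$ is the image of $\mu([\bR^2])$ under the map induced by the inclusions
\[ C^*(\Lambda)\subset C^*(H;\Lambda)\subset C^*(H;G)\subset C^*(H). \]
It vanishes by Proposition \ref{prp:swindle}.
\end{proof}

\section{Self-embeddings and the vanishing of K-theory}\label{section:vanishing}
In this section we prove Theorem \ref{thm:main2}.
The construction of \ref{para:group} applies to an arbitrary presentation, so we may look for a group $\Lambda$ which contains the group $G(P)$ built from $\Lambda$ itself.
We use the following form of the embedding of Higman--Neumann--Neumann \cite{HNN49}.
In the free group $F$ on $a_1,a_2,a_3$, put
\[ u_i:=a_2^{-i}a_1a_2^i,\qquad y_i:=a_3u_ia_3^{-1}u_i^{-1}\qquad(i\geq1). \]

\begin{lem}\label{lem:HNN}
Let $B=\langle x_1,\dots,x_n\mid R\rangle$, and let $R(y)$ be obtained from $R$ by substituting $y_i$ for $x_i$.
Then $x_i\mapsto y_i$ embeds $B$ into $\langle a_1,a_2,a_3\mid R(y)\rangle$.
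If the first presentation is aspherical, then so is the second.
\end{lem}
\begin{proof}
Each of the families $(u_i)_{i\leq n}$ and $(x_iu_i)_{i\leq n}$ freely generates a subgroup of $B\ast F(a_1,a_2)$, as one sees by projecting to $F(a_1,a_2)$.
Form the HNN extension with stable letter $a_3$ and relations $a_3u_ia_3^{-1}=x_iu_i$.
It contains $B$, and its standard presentation is aspherical if that of $B$ is.
The new relations say that $x_i=y_i$. Using them to eliminate the $x_i$ does not change the homotopy type of the presentation complex.
\end{proof}

Take $m=3$ in \ref{para:group}. For a family $P$ of words in $F$, list the generators of $G(P)\ast\bZ^2$ as $x_1,\dots,x_n$, beginning with the three generators of $\langle a_1,a_2,a_3\mid P\rangle$.
Let $R$ be the family of words in $F$ obtained from the relators $r_e$ and the commutator relator of $\bZ^2$ by the substitution $x_i\mapsto y_i$. It does not depend on $P$.
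Let $\varphi\colon F\to F$ be the endomorphism with $\varphi(a_i)=y_i$ for $i=1,2,3$.
Lemma \ref{lem:HNN} gives an embedding
\begin{equation}\label{eq:embed}
G(P)\ast\bZ^2\hookrightarrow\langle a_1,a_2,a_3\mid R\sqcup\varphi(P)\rangle ,
\end{equation}
whose restriction to $\langle a_1,a_2,a_3\mid P\rangle$ is induced by $\varphi$.
By Lemmas \ref{lem:group} and \ref{lem:HNN}, the presentation on the right is aspherical if $\langle a_1,a_2,a_3\mid P\rangle$ is.

Now we set
\[ P:=\bigsqcup_{i\geq0}\varphi^i(R),\qquad \Lambda:=\langle a_1,a_2,a_3\mid P\rangle . \]
Since $R\sqcup\varphi(P)=P$, the target of \eqref{eq:embed} is $\Lambda$ itself.
Therefore $\varphi$ induces an injective endomorphism of $\Lambda$, the group $\Lambda$ contains $\bZ^2$, and there is a copy $G$ of $G(P)$ with
\begin{equation}\label{eq:sandwich}
\varphi(\Lambda)\subset G\subset\Lambda ,
\end{equation}
in which $\varphi(\Lambda)$ is the standard copy of $\Lambda$.
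Let $Q$ be the ascending HNN extension of $\Lambda$ along $\varphi$, with stable letter $\tau$.

\begin{lem}\label{lem:Q}
The presentation
$\langle a_1,a_2,a_3,\tau\mid \tau a_i\tau^{-1}=\varphi(a_i)\ (i=1,2,3),\ R\rangle$
of $Q$ is aspherical.
\end{lem}
\begin{proof}
Starting from the empty family of relators and applying the observation after \eqref{eq:embed} repeatedly, we see that the presentation with relators $R\sqcup\dots\sqcup\varphi^i(R)$ is aspherical for every $i$.
The presentation complex $Z$ of $\Lambda$ is the increasing union of these complexes, so it is aspherical.

Realize $\varphi$ by a self-map of $Z$ which sends the cell $\varphi^i(r)$ onto the cell $\varphi^{i+1}(r)$ for each $r\in R$.
This map is injective on $\pi_1$, so its mapping torus is aspherical, with fundamental group $Q$.
The mapping torus is obtained from the presentation complex in the statement by attaching, successively for $i=0,1,\dots$, the $3$-cells $\varphi^i(r)\times[0,1]$ together with their free faces $\varphi^{i+1}(r)$.
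These attachments do not change the homotopy type.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
The group $Q$ is finitely generated, has an aspherical presentation by Lemma \ref{lem:Q}, and contains $\bZ^2$.
By Proposition \ref{prp:max}, the class $\mu_{\max}([\bZ^2])$ has infinite order.

It remains to compute $\K_*(C^*(Q))$.
The subgroups $\Lambda_i:=\tau^{-i}\Lambda\tau^i$ increase with $i$. Their union $\Lambda_\infty$ is normal in $Q$, and $Q=\Lambda_\infty\rtimes\bZ$.
Conjugating \eqref{eq:sandwich} by $\tau^{-i-1}$ gives
\[ \Lambda_i\subset\tau^{-i-1}G\tau^{i+1}\subset\Lambda_{i+1}. \]
By Proposition \ref{prp:swindle}, each inclusion $C^*(Q;\Lambda_i)\to C^*(Q;\Lambda_{i+1})$ is therefore zero in K-theory.
The inductive limit of these algebras is $C^*(Q;\Lambda_\infty)$, and so $\K_*(C^*(Q;\Lambda_\infty))=0$.
By \eqref{eq:crossed}, we have
\[ C^*(Q)\cong C^*(Q;\Lambda_\infty)\rtimes\bZ . \]
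The Pimsner--Voiculescu exact sequence \cite{PV80} now shows that $\K_*(C^*(Q))=0$.
\end{proof}

\end{document}
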